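\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bg}{\bar g}
\DeclareMathOperator{\Rc}{R}
\DeclareMathOperator{\Or}{O}
\DeclareMathOperator{\id}{id}

\begin{document}
\title[Positive curvature operators up to one eigenvalue]
{Every manifold has a metric whose curvature operator is positive up to one eigenvalue}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $\lambda_1\le\dots\le\lambda_N$, $N=\binom n2$, be the eigenvalues of the
curvature operator of a Riemannian $n$-manifold. Meyer showed in 1971 that a
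closed orientable manifold with $\lambda_1>0$ is a real homology sphere
\cite{Me}. Hamilton proved that in dimension four it is a spherical space form
\cite{Ha}. B\"ohm and Wilking obtained this conclusion in all dimensions, and they
only needed $\lambda_1+\lambda_2>0$ \cite{BW}. Their hypothesis has since been
weakened in two directions. One uses isotropic curvature \cite{MM}, \cite{BS}
and has led to a classification in every dimension \cite{Br}, \cite{BT}. The
other stays with the eigenvalues: by Petersen and Wink, Meyer's conclusion holds
if $\lambda_1+\dots+\lambda_{\lceil n/2\rceil}>0$ \cite{PW}, and Wink has relaxed
this further for $n\ge6$ \cite{Wi}.

Each of these eigenvalue conditions says two things. All but a few of the $N$
eigenvalues are positive, and the remaining ones are not too negative. It is
natural to ask how much of the rigidity is due to the first statement. We show
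that none of it is, even if only a single eigenvalue is exempt.

\begin{mainthm}\label{thm1}
For each $n\ge3$ there is a constant $\Lambda=\Lambda(n)$ such that every smooth
$n$-manifold without boundary carries a complete Riemannian metric with
\[
 -\Lambda\le\lambda_1\quad\text{ and }\quad
 1\le\lambda_2\le\dots\le\lambda_N\le\Lambda
\]
at all points.
\end{mainthm}

The theorem applies to tori, to hyperbolic manifolds, to exotic spheres without
metrics of positive scalar curvature, and to open manifolds of infinite
topological type. Each Jacobi operator $v^\perp\to v^\perp$, $|v|=1$, of such a
metric has at most one eigenvalue below one. If $(M,g_0)$ is closed, the metric
can be chosen $\Lambda$-bi-Lipschitz to any sufficiently large multiple of $g_0$.

Since $\Lambda$ does not depend on the manifold, the theorem of B\"ohm and Wilking
and Theorem~\ref{thm1} describe the two ends of one family of pinching conditions,
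\begin{equation}\label{family}
 \lambda_1+a\lambda_2>0\,.
\end{equation}
For $a\le1$ a closed manifold satisfying \eqref{family} is a space form. For
$a\le\lceil n/2\rceil-1$ its orientable cover is a real homology sphere, and for
$a\le N-1$ it has positive scalar curvature. For $a>\Lambda(n)$ it can be any
manifold.

The closest earlier results known to us are two flexibility theorems. Gromov
proved that every open manifold has an incomplete metric with positive curvature
operator \cite{G1}, and Lohkamp proved that every manifold of dimension at least
three has a complete metric of negative Ricci curvature \cite{Lo}. We use
Gromov's theorem. The difficulty is to close up his metrics, since by \cite{BW}
this cannot be done with $\lambda_1>0$ unless the manifold is a space form.

We first close them up with singularities. Let $U$ be an open convex
$\Or(n)$-invariant set of algebraic curvature operators which contains the
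curvature operator $I$ of the unit sphere. A \emph{$U$-metric} is a smooth metric
whose curvature operators lie in $U$. A \emph{conical $U$-metric} on $M$ is a
$U$-metric on the complement of finitely many disjoint embedded $(n-2)$-spheres,
each of which has a tubular neighbourhood $\Sph^{n-2}\times D^2$ on which the
metric equals $\pi^*\bg$. Here
\[
 \pi(x,\rho e^{i\theta})=(x,\rho e^{2i\theta})\,,
\]
and $\bg$ is a $U$-metric on $\Sph^{n-2}\times D^2$ which induces on
$\Sph^{n-2}\times\{0\}$ a metric with positive curvature operator. The last
requirement is empty for $n=3$. Thus the cone angle is $4\pi$.

\begin{mainthm}\label{thm2}
Every closed manifold of dimension $n\ge3$ carries a conical $U$-metric. In
particular, for each $\eps>0$ it carries a conical metric with
$1-\eps<\lambda_1\le\lambda_N<1+\eps$.
\end{mainthm}

This should be compared with the orbifold version of the main theorem of
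\cite{BW}. If the cone angles are of the form $2\pi/k$, then positive curvature
operator forces the space to be a finite quotient of the sphere.

The essential point in Theorem~\ref{thm2} is that the singular spheres are smooth
and disjoint. A triangulation also gives a spherical metric with singularities in
codimension two, as in Alexander's branched coverings \cite{Al}. But there the
singular strata meet, and where they meet a direct smoothing produces several
negative eigenvalues. Our construction rests on a local move. We slit the
manifold along a small $(n-1)$-disc and insert a sphere slit in the same way.
This creates one singular sphere, and it allows the metrics on the two sides of
the slit to differ. Repeating the move on parallel hypersurfaces, we can pass
from any $U$-metric to any other across an arbitrarily thin collar. Singularities
serve here to remove a rigidity, as folds do in Eliashberg's work \cite{El}.

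In Section~\ref{sec:smooth} we smooth the singularities at the cost of one
eigenvalue. Smoothing a branched metric along a totally geodesic locus goes back
to Gromov and Thurston \cite{GT}. Our spheres are not totally geodesic, and we
deal with the resulting terms by a fast oscillation in the spirit of convex
integration \cite{G2}. In Sections~\ref{sec:uniform} and~\ref{sec:main} we apply
the construction locally, using only finitely many models. This gives the uniform
constant and completeness.

\section{Preliminaries}\label{sec:prelim}

Throughout $n\ge3$. A \emph{domain} is a compact, possibly empty, submanifold of
codimension zero with smooth boundary. We regard the curvature operator $\Rc$
also as a quadratic form on $\Lambda^2T_pM$. By the minimax principle,
$\lambda_2>0$ if and only if $\Rc$ is positive definite on some hyperplane.

For selfadjoint endomorphisms $A,B$ we put
\[
 (A\wedge B)(v\wedge w)=\tfrac12(Av\wedge Bw+Bv\wedge Aw)\,.
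\]
Then $A\wedge B\ge0$ if $A,B\ge0$, and $P\wedge P=0$ if $P$ has rank one. We will
also use the following elementary fact, which holds uniformly in compact families:
\begin{equation}\label{finsler}
 \text{if } Q\ge0 \text{ and } \Rc>0 \text{ on } \ker Q,
 \text{ then } \Rc+KQ>0 \text{ for large } K.
\end{equation}

Let $g=dt^2+h_t$ be a metric on the product of a manifold $F$ and an interval.
The restriction $\Rc^\top$ of the form $\Rc$ to $\Lambda^2TF$ is called the
\emph{tangential part} of the curvature. By the Gauss equation
\begin{equation}\label{gauss}
 \Rc^\top=\Rc_{h_t}-B\wedge B\,,\qquad B=\tfrac12h_t^{-1}\partial_th_t\,.
\end{equation}
The second derivative $\partial_t^2h_t$ enters the curvature only through the
term $-\frac12\partial_t^2h_t(v,w)$ in
$\langle\Rc(\partial_t\wedge v),\partial_t\wedge w\rangle$.

Until the end of Section~\ref{sec:glue} we fix a set $U$ as in the introduction.

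\begin{thm}[Gromov]\label{gromov}
A manifold without compact components carries a $U$-metric. Any two $U$-metrics
on it are joined by a path of $U$-metrics which is continuous in the compact-open
$C^\infty$ topology.
\end{thm}

This is a special case of the parametric $h$-principle for open,
diffeomorphism invariant differential relations on open manifolds, see \cite{G1}
or \cite[Section 7.2]{EM}. It states that the inclusion of the genuine solutions
into the formal solutions is a weak homotopy equivalence. In our case the formal
solutions are the sections of a bundle with contractible fibre. Indeed, the
$1$-jets of metrics at a point form a convex set, and for a fixed $1$-jet the
curvature operator is a surjective affine function of the second derivatives.

The next lemma is the usual logarithmic cutoff argument, compare \cite{BH}.

\begin{lem}\label{close}
Every point in a manifold with a $U$-metric $g$ has a neighbourhood which embeds
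isometrically into $\Sph^n$ equipped with a suitable $U$-metric.
\end{lem}

\begin{proof}
Write $g$ in normal coordinates at the given point $p$, and write the round
metric $g_1$ in normal coordinates as well. Their $1$-jets at the origin agree.
For $\eta>0$ choose a function $\chi$ with values in $[0,1]$, supported in
$|x|<\eta$ and equal to one near the origin, such that
$|x||d\chi|+|x|^2|\partial^2\chi|\le\eta$. On $|x|<\eta$ the curvature operator
of $g_1+\chi(g-g_1)$ is
\[
 \chi\Rc_g(p)+(1-\chi)I+O(\eta)\,.
\]
The segment from $\Rc_g(p)$ to $I$ is a compact subset of $U$. Hence for small
$\eta$ we obtain a $U$-metric on $\Sph^n$.
\end{proof}

\section{A Gluing Construction for Positively Curved Metrics}\label{sec:glue}

In this section we prove Theorem~\ref{thm2}. We identify $\Sph^n$ with
$\R^n\cup\{\infty\}$, denote by $B_r\subset\R^n$ the open ball of radius $r$, and
put $D=\bar B_1\cap\{x_n=0\}$. The following lemma is the local move.

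\begin{lem}\label{move}
Let $g,g'$ be $U$-metrics on $\Sph^n$ which agree outside a compact subset of
$B_1$. Suppose that $g$ induces on $\partial D$ a metric with positive curvature
operator, and let $L$ be a neighbourhood of $D$. Then there is a conical
$U$-metric on $\Sph^n$, singular only along $\partial D$, which outside a compact
subset of $L$ equals $g$ on $\{x_n\le0\}$ and $g'$ on $\{x_n\ge0\}$.
\end{lem}

\begin{proof}
View $\Sph^n$ as the unit sphere in $\R^{n-1}\times\C$ by means of the
stereographic projection
$(y,z)\mapsto(y,\operatorname{Im}z)/(1+\operatorname{Re}z)$. Then
$\partial D=\{z=0\}$. On its complement we use the coordinates $y$, $|y|<1$, and
$\theta=\arg z\in[-\pi,\pi]$. The interior of $D$ is $\{\theta=0\}$, the ball
$B_1$ is $\{|\theta|<\pi/2\}$, and $x_n$ has the sign of $\sin\theta$.

Choose $\delta>0$ so small that $L$ contains the sets $\{|z|\le\delta\}$ and
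$\{|\theta|\le\delta\}$. Let $\beta_0(\theta)\ge0$ be a smooth function with
support in $(-\delta,\delta)$ and integral $2\pi$. Let $\chi(y)\in[0,1]$ be a
smooth function which equals one for $|z|\le\delta/2$ and vanishes for
$|z|\ge\delta$. Put
\[
 \Theta(y,\theta)=\theta+\int_{-\pi}^\theta
   \bigl(\chi(y)+(1-\chi(y))\beta_0(\tau)\bigr)\,d\tau\ \in[-\pi,3\pi]\,.
\]
Since $\partial_\theta\Theta\ge1$ and $\Theta(y,\pi)-\Theta(y,-\pi)=4\pi$, the map
$\Psi(y,\theta)=(y,\Theta\bmod2\pi)$ is a smooth twofold covering of
$\Sph^n\setminus\partial D$ by itself. Near $\partial D$ we have
$\Theta=2\theta+\pi$. Where $|z|>\delta$ and $|\theta|>\delta$ we have
$\Theta=\theta$ if $\theta<0$, and $\Theta=\theta+2\pi$ if $\theta>0$. So $\Psi$
is the identity there.

Define the new metric to be $\Psi^*g$ where $\Theta\le\pi$ and $\Psi^*g'$ where
$\Theta\ge\pi$. The definition changes along $\{\Theta=\pi\}$ and along
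$\{\theta=\pm\pi\}$. Both sets are mapped into $\{\theta=\pi\}$, and near this set
$g=g'$. Hence the result is a $U$-metric on $\Sph^n\setminus\partial D$. Since
$g=g'$ near $\partial D$ as well, it is conical. Outside a compact subset of $L$
it has the asserted form.
\end{proof}

\begin{prop}\label{bridge}
Let $F$ be a closed $(n-1)$-manifold and let $g_0,g_1$ be $U$-metrics on
$F\times\R$. Then there is a conical $U$-metric on $F\times\R$ which equals $g_0$
for $t\le-1$ and $g_1$ for $t\ge1$. Its singular spheres can be chosen to have
arbitrarily small diameter with respect to any given metric.
\end{prop}

\begin{proof}
By Theorem~\ref{gromov} there is a path $g_s$ of $U$-metrics from $g_0$ to $g_1$.
Cover $F$ by finitely many compact sets, each contained in a chart. For a point
$x$ in one of these sets and small $r>0$ we call
\[
 B_4\to F\times\R\,,\qquad(\xi',\xi_n)\mapsto(x+r\xi',r\xi_n)
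\]
an $r$-chart. We claim that there is an $\eps>0$ such that the following holds for
all sufficiently small $r$. If a metric $\gamma$ is $\eps$-close to some $g_s$ in
$C^2(F\times[-1,1])$, then it is a $U$-metric on $F\times[-1,1]$, and in every
$r$-chart
\begin{enumerate}
\item the restriction of $\gamma$ to $B_3$ extends to a $U$-metric on
      $\R^n\cup\{\infty\}$,
\item the spheres $\{|\xi'|=1,\ \xi_n=c\}$, $|c|\le1$, have positive curvature
      operator.
\end{enumerate}

By Lemma~\ref{close}, near any point of $F\times\{0\}$ each $g_s$ embeds into a
$U$-metric on $\Sph^n$. Using a fixed cutoff function we see that, on a slightly
smaller neighbourhood, the same is true of all metrics which are $C^2$-close to
$g_s$. By compactness of $[0,1]\times F$ we thus get an isometric embedding of
$(B_4,\gamma)$ into such a sphere. Its restriction to $\bar B_3$ extends to a
diffeomorphism of $\Sph^n$ by the disc theorem \cite[Chapter 8]{Hi}. This gives
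(1). As $r\to0$, the metrics $r^{-2}\gamma$ approach a compact set of constant
metrics on $B_4$ in the $C^2$ norm. For a constant metric the spheres in (2) are
ellipsoids, so (2) follows.

Fix such an $r$ and finitely many $r$-charts whose balls $B_{1/2}$ cover
$F\times\{0\}$. Choose functions $\chi_1,\dots,\chi_J$ with compact supports in
these balls and with sum one on $F\times[-\delta,\delta]$, where $0<\delta<r/4$.
If $s$ and $s'$ are sufficiently close, then all the metrics
\[
 g_s+(\chi_1+\dots+\chi_j)(g_{s'}-g_s)\,,\qquad 0\le j\le J\,,
\]
are $\eps$-close to $g_s$. Subdividing $[0,1]$ we therefore obtain pairs
$(\gamma_i,\gamma_i')$, $1\le i\le m$, of metrics satisfying (1) and (2) with the
following properties. The difference $\gamma_i'-\gamma_i$ is supported in the
ball $B_{1/2}$ of one of the charts, and on $F\times[-\delta,\delta]$ we have
\[
 \gamma_1=g_0\,,\qquad\gamma_i'=\gamma_{i+1}\,,\qquad\gamma_m'=g_1\,.
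\]

Divide $F\times[-\delta,\delta]$ into $m$ consecutive slabs and let $t_i$ be the
middle height of the $i$-th slab. Translate the chart belonging to
$(\gamma_i,\gamma_i')$ by $t_i$ in the $t$-direction. In the translated chart
$\gamma_i'-\gamma_i$ has compact support in $B_1$, and $D$ lies at height $t_i$.
By (1) we can extend $\gamma_i$ from a neighbourhood of $\bar B_1$ to a $U$-metric
on $\Sph^n$. Adding $\gamma_i'-\gamma_i$ we get such an extension of $\gamma_i'$.

Now apply Lemma~\ref{move} with a small neighbourhood $L$ of $D$ inside the slab.
On the rest of the slab use $\gamma_i$ for $t\le t_i$ and $\gamma_i'$ for
$t\ge t_i$. This defines a conical $U$-metric on the slab which equals $\gamma_i$
near the bottom and $\gamma_i'$ near the top. These metrics fit together with each
other, with $g_0$ below and with $g_1$ above. The singular spheres lie in
different slabs, and their diameters are $O(r)$.
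\end{proof}

Theorem~\ref{thm2} is the case $A=\emptyset$ of the following

\begin{cor}\label{extend}
Let $V$ be a closed connected $n$-manifold, $A\subset V$ a domain and $g$ a
$U$-metric defined near $\partial A$. Then there is a conical $U$-metric on
$V\setminus A$ which agrees with $g$ near $\partial A$ and whose singular spheres
have arbitrarily small diameter with respect to any given metric on $V$.
\end{cor}

\begin{proof}
We may assume $A\neq V$. Choose a closed ball in $V\setminus A$ with centre $p$.
By Theorem~\ref{gromov} there is a $U$-metric $g'$ on $V\setminus\{p\}$. Use
Proposition~\ref{bridge} in an outer collar of $\partial A$ to pass from $g$ to
$g'$. Use it again in a collar of the boundary of the ball to pass from $g'$ to a
metric of constant curvature one on the ball.
\end{proof}

\section{Smoothing the Singularities}\label{sec:smooth}

From now on $U$ is the cone of positive curvature operators. We begin by showing
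that along a family of closed hypersurfaces only the tangential part of the
curvature matters.

\begin{lem}\label{laminate}
Let $F$ be closed and let $g=dt^2+h_t$ be a metric on $F\times[a,b]$. Suppose that
$\Rc^\top>0$ everywhere and that $\Rc>0$ near the boundary. Then there is a metric
with $\lambda_2>0$ which agrees with $g$ near the boundary.
\end{lem}

\begin{proof}
Choose $1$-forms $\alpha_1,\dots,\alpha_J$ on $F$ which span every cotangent
space. We view $dt\wedge\alpha_j$ as a linear form on bivectors. Then
$Q=\sum_j(dt\wedge\alpha_j)^2$ is a nonnegative quadratic form with kernel
$\Lambda^2TF$. Let $\chi(t)\in[0,1]$ have compact support in $(a,b)$ and be equal
to one on an interval outside whose interior $\Rc>0$. By \eqref{finsler} there is
a $K>0$ such that $\Rc+K\chi Q>0$ everywhere.

Let $\varphi$ be a smooth function of period one with $\varphi''=-1$ outside
$\Z+(0,1/J)$. Put $\tau_j=t/\eps-j/J$ and
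\[
 \tilde h_t=h_t+2K\eps^2\chi(t)\sum_{j=1}^J\varphi(\tau_j)\,\alpha_j^2\,.
\]
All derivatives of $\tilde h_t-h_t$ of order at most two are $O(\eps)$, except for
the second derivative in $t$. Hence the curvature of $dt^2+\tilde h_t$ is
\[
 \tilde\Rc=\Rc-K\chi\sum_{j=1}^J\varphi''(\tau_j)\,(dt\wedge\alpha_j)^2+O(\eps)\,.
\]
For each $t$ there is at most one index $j$ with $\varphi''(\tau_j)\ne-1$. On the
kernel of the corresponding form $dt\wedge\alpha_j$ we have
$\tilde\Rc=\Rc+K\chi Q+O(\eps)$. This is positive for small $\eps$, and the kernel
has codimension at most one.
\end{proof}

\begin{prop}\label{smooth}
Let $\Sigma=\Sph^{n-2}$ and let $\pi^*\bg$ be a conical $U$-metric on
$\Sigma\times D^2$. Then there is a smooth metric on $\Sigma\times D^2$ with
$\lambda_2>0$ which agrees with $\pi^*\bg$ outside an arbitrarily small
neighbourhood of $\Sigma=\Sigma\times\{0\}$.
\end{prop}

\begin{proof}
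Let $y=\rho e^{i\theta}$ be the coordinate on $D^2$. Let $g_\Sigma$ be the metric
which $\bg$ induces on $\Sigma$ and $\Rc_\Sigma>0$ its curvature operator. By the
uniqueness of tubular neighbourhoods \cite[Chapter 4]{Hi} we can pull back $\bg$
by a diffeomorphism, fixing $\Sigma$ and supported near it, so that the product
coordinates become Fermi coordinates near $\Sigma$. Thus we may assume that $\bg$
has the form $d\rho^2+\bar h_\rho$ for small $\rho$ and equals
$g_\Sigma+|dy|^2$ at the points of $\Sigma$.

We will construct a smooth metric of the form $d\rho^2+h_\rho$ which equals
$\pi^*\bg$ for $\rho\ge\rho_0$, has $\Rc>0$ near $\Sigma$, and has $\Rc^\top>0$
for all $\rho>0$. Here $\rho_0$ can be taken arbitrarily small.
Lemma~\ref{laminate} with $F=\Sigma\times\Sph^1$ then finishes the proof.

In the first step we join $\bg$ to a rotationally symmetric metric. The tensor
\[
 q=\rho^2(g_\Sigma+\rho^2d\theta^2)=|y|^2g_\Sigma+(y_1dy_2-y_2dy_1)^2
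\]
is smooth and vanishes to second order along $\Sigma$. For $C>0$ and $s\in[0,1]$
put
\[
 g^s=s\bg+(1-s)\bigl(g_\Sigma+|dy|^2-Cq\bigr)=d\rho^2+h^s_\rho\,.
\]
The second fundamental form of $\Sigma$ in $g^s$ is $s$ times the one in $\bg$. By
the Gauss equation, the restriction of the curvature of $g^s$ to
$\Lambda^2T\Sigma$ is therefore
\[
 (1-s^2)\Rc_\Sigma+s^2\,\Rc_{\bg}|_{\Lambda^2T\Sigma}>0\,.
\]
At the points of $\Sigma$ the summand $-(1-s)Cq$ adds $(1-s)CQ$ to the curvature
operator. Here $Q$ is zero on $\Lambda^2T\Sigma$, one on the mixed planes and
three on the normal plane. For $C=0$ the curvature operator of $g^s$ along
$\Sigma$ is positive if $s$ is close to one. For the remaining $s$ we apply
\eqref{finsler}. Thus for large $C$ there is a $c>0$ such that $\Rc_{g^s}\ge c$ on
a fixed neighbourhood of $\Sigma$ for all $s\in[0,1]$.

In the second step we let $s$ depend on $\rho$. Consider $d\rho^2+h_\rho$ with
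\[
 h_\rho=e^{2\psi(\rho)}h_\rho^{s(\rho)}\,,
\]
where $0\le\psi\le1$, $|\psi'|\le1$ and $\rho|s'|\le1$. All norms below refer to
$h^s_\rho$, and the implied constants depend only on the family $g^s$. Let $P$ be
the orthogonal projection onto $\R\partial_\theta$. The shape operator of the tube
of radius $\rho$ in $g^s$ is $\rho^{-1}P+B_0$ with $B_0=O(1)$. Moreover
$\partial_sh^s_\rho=O(\rho)$, because $\partial_sg^s$ is a smooth tensor which
vanishes on $\Sigma$. Hence the shape operator $B$ of the new metric satisfies
\[
 e^\psi B=\frac{e^\psi}{\rho}P+B_0+E\,,\qquad
 E=e^\psi\psi'\id+O(\psi+\rho|s'|)\,.
\]
The intrinsic curvature operator of $h_\rho$ is $e^{-2\psi}$ times that of
$h_\rho^s$. Using \eqref{gauss} and $P\wedge P=0$ we obtain
\begin{equation}\label{tube}
 e^{2\psi}\Rc^\top=\Rc^\top_{g^s}-\frac2\rho\,P\wedge E'-2B_0\wedge E-E\wedge E\,,
\end{equation}
where
\[
 E'=(e^\psi-1)B_0+e^\psi E=e^{2\psi}\psi'\id+O(\psi+\rho|s'|)\,.
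\]
Consequently there are constants $C_1\ge1$ and $\eta\in(0,1)$ such that
\begin{equation}\label{cond}
 C_1(\psi+\rho|s'|)\le-\psi'\le\eta
\end{equation}
implies $\Rc^\top>0$. Indeed, the first inequality gives $E'\le0$, so that the
unbounded term in \eqref{tube} is nonnegative. The two inequalities together give
$E=O(\eta)$, so that for small $\eta$ the last two terms are smaller than $c$.

To satisfy \eqref{cond}, take a small $\rho_0\le1/(2C_1)$. Let $\psi$ be a smooth
convex function with $\psi=0$ for $\rho\ge\rho_0$ and $\psi'=-\eta$ for
$\rho\le\rho_0/2$. By convexity $C_1\psi\le-\psi'/2$. Since $\int_0d\rho/\rho$
diverges, we can choose $s(\rho)$ with $\rho|s'|\le\eta/(2C_1)$ such that $s=1$
for $\rho\ge\rho_0/2$ and $s=0$ on some interval $(0,\rho_1]$.

In the last step we pull back by $\pi$. The resulting metric has $\Rc^\top>0$ and
equals $\pi^*\bg$ for $\rho\ge\rho_0$. For $\rho\le\rho_1$ it is
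\[
 d\rho^2+w^2g_\Sigma+f^2d\theta^2\,,\qquad
 w=e^\psi\sqrt{1-C\rho^2}\,,\quad f=2\rho w\,.
\]
For any doubly warped metric of this form the curvature operator is block
diagonal, with blocks
\[
 \frac{\Rc_\Sigma-w'^2I}{w^2}\,,\qquad-\frac{w'f'}{wf}\,,\qquad
 -\frac{w''}{w}\,,\qquad-\frac{f''}{f}\,.
\]
The first two blocks form $\Rc^\top$. In our case $w'<0$, and hence $f'>0$. We now
change $w$ and $f$ for $\rho<\rho_1/2$. Choose the new $w'$ negative, no larger in
absolute value than the old one, and equal to $-2\rho$ near zero. Choose the new
$f$ with $f'>0$ and with $f=\sin\rho$ near zero. Then $\Rc^\top$ stays positive.
The metric now extends smoothly over $\Sigma$, and near $\Sigma$ all four blocks
are positive.
\end{proof}

Combining Proposition~\ref{smooth} with Corollary~\ref{extend} gives

\begin{cor}\label{soft}
Let $V$ be a closed connected Riemannian $n$-manifold, $A\subset V$ a domain, $g$
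a metric with $\lambda_1>0$ defined near $\partial A$, and $\eps>0$. Then there
are a smooth metric on $V\setminus A$, agreeing with $g$ near $\partial A$, and
finitely many disjoint compact sets $Z_i\subset V\setminus A$ of diameter less
than $\eps$, such that $\lambda_2>0$ everywhere and $\lambda_1>0$ outside the
interiors of the $Z_i$.
\end{cor}

For $A=\emptyset$ this already shows that every closed manifold has a metric with
$\lambda_2>0$.

\section{Constructing Uniform Extensions from Finitely many Models}
\label{sec:uniform}

The ratio $\lambda_1/\lambda_2$ in Corollary~\ref{soft} depends on all the choices
made. We now show that finitely many choices suffice.

Let $g$ be a metric on an open subset of a Riemannian manifold $(M,g_0)$.
Derivatives, norms and distances refer to $g_0$. We call $g$ \emph{$K$-bounded} if
\[
 K^{-1}g_0\le g\le Kg_0\quad\text{ and }\quad|\nabla^jg|\le K\ \text{ for }j=1,2,3\,.
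\]
We call it \emph{$(K,\eps)$-controlled} if in addition
\begin{enumerate}
\item $\lambda_2\ge1/K$ everywhere,
\item $\lambda_1\ge1/K$ outside the union of a family of \emph{exceptional sets},
      which have diameters at most $\eps$ and mutual distances at least $1/K$.
\end{enumerate}

\begin{prop}\label{uniform}
Let $T$ be a flat $n$-torus, $A\subset T$ a domain, $W$ an open neighbourhood of
$\partial A$, and $K,\eps>0$. Then there is a $K'$ with the following property.
For every $K$-bounded metric $g$ on $W$ with $\lambda_1\ge1/K$ there is a
$(K',\eps)$-controlled metric on $T\setminus A$ which agrees with $g$ near
$\partial A$ and whose exceptional sets have distance at least $1/K'$ from $A$.
\end{prop}

\begin{proof}
Fix an outer collar $X=\partial A\times[0,1]\subset W$. Fix a function
$\chi\colon X\to[0,1]$ which vanishes near $\partial A\times\{0\}$ and equals one
near $\partial A\times\{1\}$. Let $\mathcal G$ be the set of all metrics $g$ as in
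the statement. There is a $\delta>0$ such that $(1-\chi)g+\chi g'$ has
$\lambda_1\ge1/(2K)$ whenever $g,g'\in\mathcal G$ are $\delta$-close in $C^2(X)$.

By the Arzel\`a--Ascoli theorem there are $g_1,\dots,g_k\in\mathcal G$ such that
every $g\in\mathcal G$ is $\delta$-close to one of them. For each $g_i$ apply
Corollary~\ref{soft} once to the domain $A\cup X$, and call the resulting metric
$\hat g_i$. Given $g$, choose a $g_i$ which is $\delta$-close to it. Use
$(1-\chi)g+\chi g_i$ on $X$ and $\hat g_i$ outside $A\cup X$. The bounds on $X$
depend only on $K$ and $\chi$, and outside $A\cup X$ only $k$ different metrics
occur.
\end{proof}

\section{Proof of the Main Result}\label{sec:main}

Let $M$ be a smooth $n$-manifold. By a theorem of Greene \cite{Gr} it carries a
complete metric $g_0$ with positive injectivity radius whose curvature tensor is
bounded together with each of its covariant derivatives. If $M$ is closed, any
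metric will do. We multiply $g_0$ by a large constant, so that the injectivity
radius exceeds $20$ and so that, in normal coordinates on any ball $B(p,20)$, the
metric $g_0$ differs from the Euclidean metric by at most $1/100$ in the $C^3$
norm. On $B(p,4)$ the two distance functions then agree up to one per cent, and
the two notions of $K$-boundedness agree up to a factor depending only on $n$.

Let $S\subset M$ be a maximal subset whose points have mutual distances at least
one. The number of its points within distance $10$ of a given point is bounded in
terms of $n$. Hence we can write $S=S_1\cup\dots\cup S_m$, with $m$ depending only
on $n$, such that distinct points of the same $S_j$ have distance greater than
$10$. Put $\mu=1/m$, $r_j=2-j\mu$ and
\[
 \Omega_j=\bigcup_{p\in S_1\cup\dots\cup S_j}B(p,r_j)\,.
\]
Then $\Omega_0=\emptyset$ and $\Omega_m=M$.

\begin{prop}\label{induct}
For $0\le j\le m$ there is a constant $K_j$, depending only on $n$, such that
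$\Omega_j$ carries a $(K_j,\mu/10)$-controlled metric.
\end{prop}

\begin{proof}
For $j=0$ there is nothing to prove. Let $g$ be a $(K_{j-1},\mu/10)$-controlled
metric on $\Omega_{j-1}$ with exceptional sets $Z_i$. Put
$\sigma=\min\{1/K_{j-1},\mu/10\}$ and
\[
 \Omega'=\bigcup_{p\in S_1\cup\dots\cup S_{j-1}}B(p,r_j)\,.
\]
The open $\mu$-neighbourhood of $\Omega'$ is contained in $\Omega_{j-1}$. We keep
$g$ on $\Omega'$ and extend it to each of the balls $B(p,r_j)$, $p\in S_j$.

Fix $p\in S_j$ and use normal coordinates at $p$. Let
$A_p=\overline{\Omega'}\cap\bar B(p,3)$. Let $A^*$ be the closure of the union of
$A_p$ with all those $Z_i$ whose distance from $A_p$ is less than $\sigma$. Then
$A^*$ lies within distance $\mu/5$ of $A_p$, and every other $Z_i$ has distance at
least $\sigma$ from $A^*$.

The compact subsets of $\bar B_{7/2}\subset\R^n$ form a totally bounded set in the
Hausdorff metric. Hence there is a finite list of domains in $B_4$, depending only
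on $n$ and $\sigma$, such that some member $A$ of the list lies between the
Euclidean $\sigma/3$-neighbourhood and the Euclidean $2\sigma/3$-neighbourhood of
$A^*$. Let $W$ be the Euclidean $\sigma/4$-neighbourhood of $\partial A$. Its
points have Euclidean distance between $\sigma/12$ and $11\sigma/12$ from $A^*$.
Therefore $A\cup W\subset\Omega_{j-1}$, and $W$ meets none of the $Z_i$. In
particular $\lambda_1\ge1/K_{j-1}$ on $W$.

Regard $B_4$ as a subset of $T=\R^n/20\Z^n$ and apply Proposition~\ref{uniform}
with $\eps=\mu/20$. As the list of domains is finite, the constant $K'$ can be
chosen to depend only on $n$. On $B(p,r_j)$ we use $g$ inside $A$ and the new
metric outside $A$. Since $\Omega'\cap B(p,r_j)\subset A$, this agrees with $g$ on
the overlap with $\Omega'$. The balls belonging to different points of $S_j$ are
disjoint, so we obtain a smooth metric on $\Omega_j$.

As exceptional sets we take the parts of the old $Z_i$ on which $g$ was kept, and
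the intersections of the new exceptional sets with the balls $B(p,r_j)$. It
remains to check their mutual distances. New sets belonging to different points
of $S_j$ are far apart. A point at which $g$ was kept, and which has distance less
than one from $B(p,r_j)$, lies in the domain $A$ chosen for $p$. So it has
distance at least $1/(2K')$ from the new sets belonging to $p$. This completes the
induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
For $j=m$ we obtain a $K_m$-bounded metric $g$ on $M$ with $\lambda_2\ge1/K_m$. It
is complete because $g\ge K_m^{-1}g_0$. Its curvature is bounded in terms of $n$
and $K_m$, hence in terms of $n$. The metric $K_m^{-1}g$ has $\lambda_2\ge1$ and
is bi-Lipschitz to $g_0$ with a constant depending only on $n$.
\end{proof}

\begin{rem}
\begin{enumerate}
\item[1.] The torus has no metric of positive scalar curvature \cite{GL}, so
$\Lambda(n)\ge N-1$. Our argument gives no explicit upper bound. We do not know
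whether \eqref{family} can be satisfied on every closed manifold as soon as
$a>N-1$.
\item[2.] The cone defined by \eqref{family} is convex for $0\le a\le1$, and this
is the range covered by the Ricci flow argument in \cite{BW}. The present paper
does not decide for which $a>1$ the condition still characterizes space forms.
\item[3.] Positivity of the curvature enters the proof of Theorem~\ref{thm2} only
through Lemma~\ref{close}. The model inserted along the slit has to be a sphere in
order to leave the topology unchanged. For this reason the construction has no
counterpart for negative curvature.
\end{enumerate}
\end{rem}

\begin{thebibliography}{MM}
\bibitem[Al]{Al} J.~W. Alexander, \emph{Note on Riemann spaces}, Bull. Amer. Math.
Soc. \textbf{26} (1920), 370--372.
\bibitem[BH]{BH} C. B\"ar and B. Hanke, \emph{Local flexibility for open partial
differential relations}, Comm. Pure Appl. Math. \textbf{75} (2022), 1377--1415.
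\bibitem[BW]{BW} C. B\"ohm and B. Wilking, \emph{Manifolds with positive curvature
operators are space forms}, Ann. of Math. \textbf{167} (2008), 1079--1097.
\bibitem[Br]{Br} S. Brendle, \emph{Ricci flow with surgery on manifolds with
positive isotropic curvature}, Ann. of Math. \textbf{190} (2019), 465--559.
\bibitem[BS]{BS} S. Brendle and R. Schoen, \emph{Manifolds with $1/4$-pinched
curvature are space forms}, J. Amer. Math. Soc. \textbf{22} (2009), 287--307.
\bibitem[BT]{BT} S. Brendle and R. Tsiamis, \emph{Ricci flow on manifolds with
positive isotropic curvature in all dimensions}, arXiv:2610.02325.
\bibitem[El]{El} Y. Eliashberg, \emph{On singularities of folding type}, Math.
USSR Izv. \textbf{4} (1970), 1119--1134.
\bibitem[EM]{EM} Y. Eliashberg and N. Mishachev, \emph{Introduction to the
$h$-principle}, Grad. Stud. Math. \textbf{48}, Amer. Math. Soc., 2002.
\bibitem[Gr]{Gr} R.~E. Greene, \emph{Complete metrics of bounded curvature on
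noncompact manifolds}, Arch. Math. \textbf{31} (1978), 89--95.
\bibitem[G1]{G1} M. Gromov, \emph{Stable mappings of foliations into manifolds},
Izv. Akad. Nauk SSSR Ser. Mat. \textbf{33} (1969), 707--734.
\bibitem[G2]{G2} M. Gromov, \emph{Partial differential relations}, Springer, 1986.
\bibitem[GL]{GL} M. Gromov and H.~B. Lawson, \emph{Spin and scalar curvature in
the presence of a fundamental group I}, Ann. of Math. \textbf{111} (1980),
209--230.
\bibitem[GT]{GT} M. Gromov and W. Thurston, \emph{Pinching constants for
hyperbolic manifolds}, Invent. Math. \textbf{89} (1987), 1--12.
\bibitem[Ha]{Ha} R. Hamilton, \emph{Four-manifolds with positive curvature
operator}, J. Differential Geom. \textbf{24} (1986), 153--179.
\bibitem[Hi]{Hi} M.~W. Hirsch, \emph{Differential topology}, Grad. Texts in Math.
\textbf{33}, Springer, 1976.
\bibitem[Lo]{Lo} J. Lohkamp, \emph{Metrics of negative Ricci curvature}, Ann. of
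Math. \textbf{140} (1994), 655--683.
\bibitem[Me]{Me} D. Meyer, \emph{Sur les vari\'et\'es riemanniennes \`a
op\'erateur de courbure positif}, C. R. Acad. Sci. Paris \textbf{272} (1971),
A482--A485.
\bibitem[MM]{MM} M. Micallef and J.~D. Moore, \emph{Minimal two-spheres and the
topology of manifolds with positive curvature on totally isotropic two-planes},
Ann. of Math. \textbf{127} (1988), 199--227.
\bibitem[PW]{PW} P. Petersen and M. Wink, \emph{New curvature conditions for the
Bochner technique}, Invent. Math. \textbf{224} (2021), 33--54.
\bibitem[Wi]{Wi} M. Wink, \emph{A Thorpe trick for the Bochner technique},
arXiv:2609.11653.
\end{thebibliography}
\end{document}
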